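\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\mathsf{T}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\SL}{SL}

\title{A Cryptographic Barrier to Strongly Polynomial Tensor Scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

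\begin{abstract}
Tensor scaling asks for changes of basis that make the three marginals of a $3$-tensor uniform up to error $\eps$. It can be solved in time polynomial in the input length and $1/\eps$. Matrix scaling, frame scaling and now linear programming all have strongly polynomial algorithms, and it is natural to expect the same here. We show that tensor scaling has no strongly polynomial algorithm, \emph{even for $\eps=1/10$}, unless public keys of the Rainbow signature scheme can be distinguished from random with polynomially many field operations. This holds for randomized, non-uniform algorithms with rounding and arbitrary real constants. If the algorithm uses only arithmetic and comparisons, and its intermediate values have polynomial degree, then it yields a polynomial-size attack that recovers the secret subspaces.

The starting point is that Rainbow keys lie in the null cone with a constant gap. Under assumptions of the same kind, we deduce that null cone membership for $3$-tensors has no polynomial-time algorithm over any fixed finite field, and that slice rank cannot be approximated there within any constant factor. We also deduce that every nonzero polynomial vanishing on the null cone needs superpolynomial arithmetic circuits. This conditionally answers two questions of Garg, Ikenmeyer, Makam, Oliveira, Walter and Wigderson (CCC 2020).
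\end{abstract}

\section{Introduction}

This paper is about the following scaling problem.

\begin{definition}[Tensor Scaling]\label{d:scaling}
Let $T$ be a nonzero trilinear form on $\R^{n_1}\times\R^{n_2}\times\R^{n_3}$, and let $T_{(a)}$ be its flattening with $n_a$ rows. Its \textbf{marginals} are $\rho_a:=T_{(a)}T_{(a)}^{\Tr}/\|T\|_F^2$. We call $T$ \textbf{$\eps$-balanced} if, in the trace norm,
\[ \|\rho_a-I_{n_a}/n_a\|_1\le\eps\qquad (a=1,2,3). \]
A \textbf{scaling} of $T$ is a tensor $T(L_1\cdot,L_2\cdot,L_3\cdot)$ with $L_1,L_2,L_3$ invertible. We call $T$ \textbf{scalable} if it has a $\delta$-balanced scaling for every $\delta>0$. Given $T$ and $\eps$, the task is to find an $\eps$-balanced scaling or to report correctly that $T$ is not scalable.
\end{definition}

The tensors that are not scalable form the \emph{null cone}: they have $0$ in the closure of their orbit under $\SL_{n_1}\times\SL_{n_2}\times\SL_{n_3}$. The problem arises in invariant theory and quantum information, and it is the main test case for the scaling framework of \cite{BFGOWW}. It has a weakly polynomial algorithm.

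\begin{theorem}[\cite{BGOWW}]\label{t:weak}
Tensor scaling with $b$-bit integer entries can be solved in deterministic time $\poly(n_1n_2n_3,b,1/\eps)$.
\end{theorem}

For simpler scaling problems, the number of arithmetic operations can be made independent of $b$. Linial, Samorodnitsky and Wigderson \cite{LSW} did this for matrix scaling. Diakonikolas, Tzamos and Kane \cite{DTK} did it for the Forster transform, with $\poly(1/\eps)$ convergence. Dadush and Ramachandran \cite{DR} did it for general frame scaling, with $\log(1/\eps)$ convergence. In 2026, OpenAI gave a strongly polynomial algorithm for linear programming (see \cite{LTF}), and hence for the null cone of every torus action.

Does the whole scaling framework have strongly polynomial algorithms? We give evidence that it does not. The evidence comes from Rainbow \cite{DS}, a signature scheme whose public key is a system of quadratic forms with hidden subspaces.

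\begin{theorem}[Main Theorem (Informal)]
Suppose that $N\times N\times N$ tensor scaling with $\eps=1/10$ can be solved with $\poly(N)$ arithmetic, comparison and rounding operations. Then Rainbow keys with $2k$ forms in $3k$ variables, over suitable large prime fields, can be distinguished from random by arithmetic circuits of size $\poly(k)$.

If the algorithm uses no rounding and no real constants, and its intermediate values have polynomial degree, then the secret subspaces can be recovered by Boolean circuits of size $\poly(k)$.
\end{theorem}

The first reduction has linear overhead. Exponential security therefore gives a lower bound of $2^{\Omega(N)}$ operations, for a problem that Theorem~\ref{t:weak} solves in polynomial time.

We obtain two further consequences. The first concerns the null cone problem, whose membership in $\mathsf P$ is a central question of the area. For operator scaling it is in $\mathsf P$ over finite fields as well as over $\Q$ \cite{GGOW,IQS}. We show that a polynomial-time test for $3$-tensors over $\F_q$ would distinguish Rainbow keys over $\F_q$ (Theorem~\ref{t:finite}). The second concerns invariants. Garg et al.\ \cite[Open Problems 1 and 2]{GIMOWW} asked whether null cones are defined by succinctly encoded invariants, and whether even one invariant of $N\times N\times N$ tensors has a small circuit. Theorem~\ref{t:invariants} gives a conditional negative answer to both.

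The reductions are unconditional, but the lower bounds rest on a specific cryptographic assumption. Beullens \cite{Beu21,Beu22} showed that the Rainbow parameters submitted to NIST fall short of their security targets, and he broke the smallest second-round set in practice. We assume only \emph{asymptotic} security. His attacks, and all others that we know of, take time exponential in $k$. We do not know how to start from a worst-case assumption. Our results also leave open the complexity of the null cone problem over $\Q$ in the Turing model.

\subsection{Techniques}

The proof has three steps.

First, we show that Rainbow keys cannot be scaled. A key is a trilinear form with one hidden subspace in each factor, of relative dimensions $\frac12,\frac13,\frac13$. The form vanishes whenever two arguments lie in their hidden subspaces. So in every scaling, the three marginals put total mass at most $1$ on these subspaces, whereas uniform marginals would put mass $\frac76$. On the other hand, a generic system of quadratic forms is scalable. Every real key is therefore a limit of scalable tensors.

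Second, we turn an algorithm into an equation. An algorithm with a bounded number of steps must separate a generic key from scalable tensors arbitrarily close to it. It can do so only by testing a nonzero polynomial that vanishes on all keys. This is an algebraic identity, so it survives reduction modulo a prime, where it becomes a distinguisher. The algorithm of Theorem~\ref{t:weak} escapes the argument because its running time grows as the input approaches a key.

Third, we turn an equation of low degree into a secret key. The keys with a given secret form a linear space, and the gradient of the equation annihilates this space. One slice of the gradient is a linear map that respects the hidden subspaces and runs in the opposite direction to the slices of the key. Composing the two gives operators with a hidden invariant subspace. The difficulty is that the gradient may depend on the key in an arbitrary way and may have very low rank. We handle this with properties of random keys that hold for all vectors and subspaces simultaneously.

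\subsection{Relation to Previous Work}

\textbf{Strongly polynomial scaling}: Our second step applies to any problem, so it is worth seeing why it does no harm in \cite{DTK,DR}. An infeasible frame has a set of columns of deficient rank, so a minor vanishes. For operator scaling, the determinant of a larger matrix plays the same role \cite{IQS}. Our results say that $3$-tensors should have no substitute for these determinants.

\textbf{Barriers for tensor scaling}: Franks and Reichenbach \cite{FR} proved exponentially bad diameter and margin bounds, and Criscitiello, Nieuwboer and Walter \cite{CNW} found obstructions to interior-point methods. These results limit particular methods at high precision. Ours concerns all algorithms at constant precision, and is conditional.

\textbf{Hard equations}: Garg et al.\ \cite{GIMOWW} showed that generating sets of invariants can be hard. Bl\"aser et al.\ \cite{BILPS} proved that slice rank is NP-hard and used this to study equations of slice rank varieties. Worst-case arguments of this kind show that \emph{some} polynomial in a defining set is hard, whereas we need \emph{every} equation to be hard. The view of an equation as a distinguisher comes from algebraic natural proofs \cite{FSV,GKSS}.

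\textbf{Borrowed tools}: The generic path argument is classical \cite{BCSS}. That low slice rank implies instability is due to Blasiak et al.\ \cite{BCC}. The description of Rainbow by subspaces is due to Beullens \cite{Beu21}. Recovering a key from an invariant subspace goes back to Kipnis and Shamir \cite{KS}, and recovering it from one secret vector appears in \cite{Beu21,Peb}. Liu, Qiao, Tang and Zhang \cite{LQTZ} study a related planted problem with a single isotropic subspace. We know of no earlier work that places Rainbow keys in the null cone or relates their security to scaling.

\subsection{Strong and Weak Polynomial Time}

As in \cite{DR}, a strongly polynomial algorithm must in particular solve the problem on all real inputs with polynomially many operations. Since we prove lower bounds, we drop the space requirement and allow a generous set of operations.

\begin{definition}[Computation Tree]\label{d:tree}
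A \textbf{tree} has three kinds of nodes.
\begin{enumerate}
\item An arithmetic node creates a new value. This is a real constant, or the sum, difference, product or quotient of two inputs or earlier values. Division by zero never occurs on a valid input.
\item A query node specifies an earlier value $u$ and a closed countable set $D\subseteq\R$. It branches on the point of $D$, or the interval of $\R\setminus D$, that contains $u$.
\item A leaf accepts or rejects.
\end{enumerate}
A \textbf{randomized tree} of depth $t$ is a distribution on countably many trees of depth at most $t$. It solves \textbf{$\eps$-gap scaling} if it accepts every scalable tensor, and rejects every tensor with no $\eps$-balanced scaling, with probability at least $2/3$.
\end{definition}

Taking $D=\{0\}$ gives a comparison, and $D=2^{-b}\Z$ gives the rounding oracle of \cite{DR}. Taking $D=\{0\}\cup\{\pm2^j:j\in\Z\}$ extracts a binary exponent. Later constants may depend arbitrarily on the answers, so the model includes floating-point square roots, logarithms and eigendecompositions. Any algorithm for Definition~\ref{d:scaling} solves gap scaling, however it represents its output.

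The model does not include exact square roots. It also does not cover algorithms that are correct only on rationals of a stated length.

\subsection{Notation}

We write $X^\perp$ for the annihilator of a subspace $X$ in the dual space. For subspaces $X_1,X_2,X_3$, the equation $T(X_1,X_2,X_3)=0$ means that $T$ vanishes on their product, which we call a \emph{zero block}. The \emph{slice rank} of $T$ is the least sum of codimensions of a zero block. For linear forms $\beta,\xi$ we put $\beta\cdot\xi:=\beta\otimes\xi+\xi\otimes\beta$. Arithmetic circuits are division-free, with no bound on the degree.

\subsection{Organization}

Section~\ref{s:keys} states the main theorems and proves the scaling properties of keys. Section~\ref{s:equations} extracts an equation from an algorithm, and Section~\ref{s:recovery} extracts a secret key from an equation. Section~\ref{s:together} completes the main proofs. Sections~\ref{s:finite} and~\ref{s:invariants} treat finite fields and invariants.

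\section{Rainbow Keys and the Main Reductions}\label{s:keys}

Fix positive integers $v,o_1,o_2$ and a field $\F$. Put $m:=o_1+o_2$, $n:=v+m$, $A:=\F^m$ and $V:=\F^n$.

\begin{definition}[Rainbow Key \cite{DS}]\label{d:key}
A central map consists of $m$ quadratic forms. The first $o_1$ use only monomials $x_ix_j$ with $i\le v$ and $j\le v+o_1$. The others use only monomials $x_ix_j$ with $i\le v+o_1$. A \textbf{key} $Q:\F^n\to\F^m$ is a central map composed with invertible linear maps on both sides. Over a finite field, a random key is obtained by choosing all three maps uniformly.
\end{definition}

We work with the polar tensor
\[ P(w,x,y):=\langle w,\,Q(x+y)-Q(x)-Q(y)\rangle, \]
which we also call a key. It lies in the space $\mathcal L$ of trilinear forms on $A\times V\times V$ that are symmetric in the last two arguments. We can write $P=\Psi(\theta)$, where $\theta$ lists the coefficients of the three maps and $\Psi$ is a polynomial map with integer coefficients. Reading off the missing monomials gives the following description.

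\begin{fact}[\cite{Beu21}]\label{f:subspaces}
A key has secret subspaces $W\subseteq A$ and $O\subseteq O_1\subseteq V$, of dimensions $o_1$, $o_2$ and $m$, such that
\begin{equation}\label{e:zeros}
P(W,O,V)=0,\qquad P(A,O,O)=0,\qquad P(W,O_1,O_1)=0 .
\end{equation}
Suppose the characteristic is not $2$, and fix the two linear maps. Then $\Psi$ is a linear bijection from central maps to the subspace $\mathcal Y\subseteq\mathcal L$ defined by \eqref{e:zeros}.
\end{fact}

The next assumption is the Rainbow analogue of the key indistinguishability assumption used for oil-and-vinegar schemes, for example in \cite{MAYO}. A test \emph{distinguishes} if its acceptance probabilities on a random key and on a uniformly random quadratic map differ by at least $1/2$.

\begin{assumption}\label{a:rainbow}
Fix a \emph{ratio} $(c_0,c_1,c_2)$ of positive integers, and let $(v,o_1,o_2)=(c_0k,c_1k,c_2k)$.
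\begin{enumerate}
\item \emph{Large fields.} For every $C$ and all large $k$, no arithmetic circuit of size $k^C$ over an odd prime field, followed by a zero test, distinguishes.
\item \emph{A fixed field $\F_q$.} No randomized polynomial-time algorithm distinguishes over $\F_q$ for all large $k$.
\end{enumerate}
\end{assumption}

We can now state the two main reductions.

\begin{theorem}\label{t:main}
Suppose that a randomized tree of depth $t$ solves $\frac1{10}$-gap scaling in format $6k\times6k\times6k$. Then for infinitely many primes $p$, some arithmetic circuit over $\F_p$ of size $O(t+k^3)$ vanishes on every key with $v=o_1=o_2=k$ and is nonzero on at least $99\%$ of $\mathcal L$.

In particular, under Assumption~\ref{a:rainbow}(1) with ratio $(1,1,1)$, tensor scaling with $\eps=1/10$ has no strongly polynomial algorithm.
\end{theorem}

\begin{theorem}\label{t:recovery}
In the setting of Theorem~\ref{t:main}, suppose that the only constants are $0$ and $1$ and that every query is a comparison. Suppose also that every queried value, as a rational function of the input in lowest terms, has a numerator of degree at most $d$. Then there are a prime $p$ with $\poly(k,t,d)$ bits and a randomized Boolean circuit of size $\poly(k,t,d)$ that recovers $O$ and $W$ from a random key over $\F_p$ with probability $1-o(1)$.
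\end{theorem}

For such algorithms it is therefore enough to assume that key recovery is hard. We prove both theorems in Section~\ref{s:together}. The rest of this section shows that keys and generic tensors lie on opposite sides of the gap.

\subsection{Keys Cannot Be Scaled}

\begin{lemma}\label{l:gap}
Let $T$ have format $n_1\times n_2\times n_3$, and let $E_a$ be a subspace of the $a$th factor. Suppose that $T$ vanishes whenever two of its arguments lie in their subspaces, and that
\[ \gamma:=\sum_{a=1}^3\frac{\dim E_a}{n_a}-1>0 . \]
Then $T$ is in the null cone, over any field. Over $\R$, it has no $\eps$-balanced scaling with $\eps<2\gamma/3$.
\end{lemma}

\begin{proof}
Extend a basis of each $E_a$ to a basis of its factor, and call the basis vectors in $E_a$ special. Every nonzero entry of $T$ has at most one special index.

Give each basis vector of the $a$th factor the weight $\dim E_a/n_a$, minus $1$ if it is special. The weights in each factor sum to zero, and every nonzero entry has total weight at least $\gamma$. After clearing denominators, this is a one-parameter subgroup that sends $T$ to $0$.

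Over $\R$, every scaling of $T$ satisfies the same hypothesis, so it suffices to consider $T$ itself. Choose the bases to be orthonormal, and let $\Pi_a$ be the orthogonal projection onto $E_a$. If $T$ is $\eps$-balanced, then
\[ 1\ \ge\ \sum_{a=1}^3\tr[\Pi_a\rho_a]\ \ge\ \sum_{a=1}^3\Big(\frac{\dim E_a}{n_a}-\frac\eps2\Big)=1+\gamma-\frac{3\eps}{2}. \]
The first step holds because each squared entry is counted at most once. The second holds because $\rho_a-I/n_a$ has trace zero and trace norm at most $\eps$.
\end{proof}

By \eqref{e:zeros} and symmetry, a key satisfies the hypothesis with $(E_1,E_2,E_3)=(W,O,O)$ and
\begin{equation}\label{e:gamma}
\gamma=\frac{o_1}{m}+\frac{2o_2}{n}-1=\frac{o_2(m-v)}{mn},
\end{equation}
provided that $v<m$. For the ratio $(1,1,1)$ we get $\gamma=1/6$.

\begin{remark}
The third-round NIST parameters $(36,32,32)$, $(68,32,48)$ and $(96,36,64)$ all have $v<m$, so all of their keys lie in the null cone. For the ratio $(1,1,1)$, any two of the three relative dimensions sum to less than $1$. Thus no two of these subspaces form an obstruction to operator scaling.
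\end{remark}

\subsection{Generic Tensors Can Be Scaled}

\begin{lemma}\label{l:dense}
If a real linear space of tensors contains a $0$-balanced tensor, then its scalable tensors are dense in it.
\end{lemma}

\begin{proof}
By the Kempf--Ness theorem \cite{KN}, a $0$-balanced tensor has minimal norm in its complex orbit, so it is not in the null cone. Hence some homogeneous invariant $J$ of positive degree is nonzero on it \cite{MFK}. It follows that $J$ is nonzero on a dense subset of the space.

Let $J(T)\ne0$. Then the norms of the real scalings of $T$ with $\det L_a=1$ have a positive infimum. Take a sequence of scalings that approaches it. Their marginals are nonsingular, since otherwise the norm could be driven to zero. Scaling the $a$th factor by the multiple of $\rho_a^{-1/2}$ with determinant $1$ multiplies the squared norm by
\[ n_a\det(\rho_a)^{1/n_a}\le\tr[\rho_a]=1 . \]
So this factor tends to $1$ along the sequence. By compactness and the equality case of the AM--GM inequality, $\rho_a\to I/n_a$.
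\end{proof}

To reach a cubic format, let $U$ be the $3\times2\times2$ tensor with slices
\[ \begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\begin{pmatrix}1&0\\0&-1\end{pmatrix}. \]
It is $0$-balanced. If $P$ has format $2k\times3k\times3k$, then the Kronecker product $P\otimes U$ has format $6k\times6k\times6k$.

\begin{prop}\label{p:sides}
Let $v=o_1=o_2=k$ and $\F=\R$. If $P$ is a nonzero key, then $P\otimes U$ has no $\frac1{10}$-balanced scaling. For a dense set of $P\in\mathcal L$, the tensor $P\otimes U$ is scalable.
\end{prop}

\begin{proof}
For the first claim, apply Lemma~\ref{l:gap} to $W\otimes\R^3$, $O\otimes\R^2$ and $O\otimes\R^2$. Here $2\gamma/3=1/9$.

For the second, split $\R^{2k}$ into $k$ orthogonal planes, and take three unit vectors at angles of $120^\circ$ in each. These vectors $u_1,\dots,u_{3k}$ satisfy $\sum_ju_ju_j^{\Tr}=\frac32I$. Therefore $P_0(w,x,y):=\sum_j\langle w,u_j\rangle x_jy_j$ is a $0$-balanced element of $\mathcal L$. Marginals multiply under Kronecker products, so $P_0\otimes U$ is also $0$-balanced. Now apply Lemma~\ref{l:dense} to $\{P\otimes U:P\in\mathcal L\}$.
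\end{proof}

\section{From Algorithms to Equations}\label{s:equations}

In this section $\Psi:\R^M\to\R^K$ may be any polynomial map with integer coefficients. An \emph{equation} for $\Psi$ is a nonzero polynomial $F$ with $F\circ\Psi\equiv0$. We first find an equation on a computation path. We then make its gradient nonzero, and finally reduce it modulo a prime.

\subsection{The Generic Path}

Along any path of a tree, represent each value as a formal fraction $a/b$ of polynomials in the input. We use the usual rules for arithmetic with fractions, without cancellation. At depth $t$, both $a$ and $b$ have circuits of size $O(t)$.

\begin{prop}\label{p:path}
Consider a randomized tree of depth $t$. Suppose that it rejects $\Psi(\theta)$ with probability at least $2/3$ for almost every $\theta$, and accepts every point of a dense subset of $\R^K$ with probability at least $2/3$. Then some query node has a value $a/b$ and a point $e\in D$ such that $a-eb$ is an equation for $\Psi$ and $b\circ\Psi\not\equiv0$.
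\end{prop}

\begin{proof}
Call $a-eb$ a test polynomial whenever $a/b$ is the value at a query node and $e\in D$. There are countably many test polynomials. We can therefore choose $s=\Psi(\theta)$ with two properties: it is rejected with probability at least $2/3$, and every test polynomial that vanishes at $s$ vanishes on the whole image of $\Psi$.

Fix a tree and follow its path on input $s$. No division by zero occurs, so by induction every denominator $b$ on the path has $b(s)\ne0$. Suppose some query on the path has $a(s)/b(s)=e\in D$ with $a-eb\not\equiv0$. Then $a-eb$ is an equation, by the choice of $s$, and we are done.

Otherwise every query on the path is of one of two kinds. In the first, its value at $s$ lies outside $D$. It then stays in the same interval of $\R\setminus D$ near $s$, because $D$ is closed and $a/b$ is continuous at $s$. In the second, its value is identically $e$ near $s$. The path is finite, so a whole neighborhood of $s$ follows it.

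Suppose this second alternative holds for every tree, and take points $s_i\to s$ from the dense set. Each tree gives the same answer on $s_i$ as on $s$ for all large $i$. By dominated convergence,
\[ \Pr[s\text{ is accepted}]=\lim_{i\to\infty}\Pr[s_i\text{ is accepted}]\ge\frac23 , \]
which contradicts the choice of $s$.
\end{proof}

\subsection{Removing Multiplicity}

An equation may vanish to high order, in which case its gradient is zero on all keys. The next lemma is the only place where we use a degree bound. A circuit is \emph{constant-free} if its only constants are $0$ and $1$.

\begin{lemma}\label{l:mult}
Let $a$ and $b$ have constant-free circuits of size $\sigma$. Suppose that $a$ is an equation for $\Psi$ and that $b\circ\Psi\not\equiv0$. Suppose also that $a/b=a'/b'$ with $\deg a'\le d$ and $b'\circ\Psi\not\equiv0$. Then $\Psi$ has an equation $F$ with a constant-free circuit of size $\poly(\sigma,d,K)$ such that $(\nabla F)\circ\Psi\not\equiv0$.
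\end{lemma}

\begin{proof}
Since $\deg a\le2^\sigma$, the top homogeneous part of $a$ is nonzero at some $\Delta\in\{0,\dots,2^\sigma\}^K$. Put $f:=a/b$ and expand
\[ f(x+\tau\Delta)=\sum_{j\ge0}f_j(x)\tau^j . \]
By the choice of $\Delta$, the series $f(\Psi(\theta)+\tau\Delta)$ is nonzero. Let $\mu$ be its order in $\tau$. Then $\mu\ge1$ because $a$ is an equation. Also $\mu\le d$, because $\mu$ is the order of the nonzero polynomial $a'(\Psi(\theta)+\tau\Delta)$.

Let $F:=b^{\mu}f_{\mu-1}$. This is the coefficient of $z^{\mu-1}$ in $b(x)\,f(x+b(x)z\Delta)$. After cancelling $b(x)$, the denominator of this expression is a polynomial in $x$ and $z$ that equals $1$ at $z=0$. So truncated power series arithmetic computes $F$ from the first $\mu$ Taylor coefficients of $a$ and $b$, without division and within the stated size.

Finally, $F\circ\Psi\equiv0$ by the definition of $\mu$, and
\[ (\partial_\Delta F)\circ\Psi=\mu\,(b^\mu f_\mu)\circ\Psi\not\equiv0 , \]
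where we used $\partial_\Delta f_{\mu-1}=\mu f_\mu$ and $f_{\mu-1}\circ\Psi\equiv0$.
\end{proof}

\subsection{Reduction Modulo a Prime}

\begin{lemma}\label{l:prime}
Let $H$ be a nonzero polynomial with a circuit of size $\sigma$, and let $R\subseteq\C$ be the ring generated by its constants. For infinitely many primes $p$, some homomorphism $R\to\F_p$ keeps $H$ nonzero. If the circuit is constant-free and $\sigma$ is large, we can take $2^{3\sigma}\le p\le2^{3\sigma+1}$. In either case, the reduction of $H$ vanishes on at most a $2^\sigma/p$ fraction of its inputs.
\end{lemma}

\begin{proof}
Let $\lambda$ be a nonzero coefficient of $H$. By the Nullstellensatz, the finitely generated ring $R[1/\lambda]$ has a homomorphism to a number field. Its image lies in the ring of integers with one element inverted. Infinitely many primes split completely in the number field, and all but finitely many of them give a homomorphism $R[1/\lambda]\to\F_p$. The image of $\lambda$ is a unit.

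In the constant-free case, induction on the gates gives $|\lambda|\le2^{2^\sigma}$. So $\lambda$ has at most $2^\sigma$ prime divisors, while the stated interval contains more primes than that. The last claim is the Schwartz--Zippel lemma, with $\deg H\le2^\sigma$.
\end{proof}

\section{From Equations to Secret Keys}\label{s:recovery}

Throughout this section, $v=o_1=o_2=k$ is large and $\F=\F_p$ for a prime $p\ge2^k$. For $y\in V$, define $B_y:V\to A^*$ by $B_yx:=P(\cdot,x,y)$. By \eqref{e:zeros}, every $B_y$ maps $O$ into $W^\perp$. We show that a single nonzero map in the other direction reveals the secret.

\begin{prop}\label{p:hint}
There is a randomized algorithm running in time $\poly(k,\log p)$ with the following property for a $1-o(1)$ fraction of keys $P$. Given $P$ and \emph{any} nonzero linear map $G:A^*\to V$ with $G(W^\perp)\subseteq O$, it outputs $O$ and $W$ with probability $1-o(1)$.
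\end{prop}

We use two known algorithms.

\begin{fact}\label{f:algorithms}
The following tasks can be solved in randomized polynomial time over $\F_p$.
\begin{enumerate}
\item \cite{Ronyai} Given matrices acting on a space, compute the radical of the algebra they generate and the simple components of the quotient algebra. This gives the isotypic components of the socle: for each isomorphism type, the sum of all simple submodules of that type.
\item \cite{HW} Given polynomials in a constant number of variables, in dense representation, find a common zero over $\F_p$ if there is one.
\end{enumerate}
\end{fact}

\subsection{Properties of Random Keys}

\begin{lemma}\label{l:random}
A random key has the following properties with probability $1-o(1)$.
\begin{enumerate}
\item For every nonzero $x\in O$, we have $\{B_yx:y\in V\}=W^\perp$.
\item For every $x\notin O$, we have $\rk P(\cdot,x,\cdot)>k$.
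\item For every nonzero $w\in W$, the kernel of $P(w,\cdot,\cdot)$ has dimension at most $3k/2$.
\item If $P(Z,X,V)=0$ and $X\cap O=0$, then $\min\{\dim Z,\dim X\}\le5$.
\item For a $1-o(1)$ fraction of $y\in V$, we have $B_yO=W^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the secret subspaces, so that $P$ is uniform in $\mathcal Y$. The image of $P$ under any linear map is then uniform in the image of $\mathcal Y$. We use two kinds of elements of $\mathcal Y$:
\[ \alpha\otimes(\beta\cdot\xi)\quad\text{with}\quad
\begin{cases}\text{(a)}\ \ \alpha\in W^\perp,\ \beta\in O^\perp,\ \xi\in V^*,\\
\text{(b)}\ \ \alpha\in A^*,\ \beta\in O^\perp,\ \xi\in O_1^\perp .\end{cases} \]
Kind (b), with $\xi\in(O_1+X)^\perp$, gives the following statement.
\begin{equation}\label{e:uniform}
\text{If } X\cap O=0 \text{ and } X'\cap(O_1+X)=0, \text{ then } P \text{ is uniform on } A\times X\times X'.
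\end{equation}
Such an $X'$ exists with dimension $k-\dim X$. We also use that a uniform $r\times r'$ matrix with $r\le r'$ has rank at most $r-c$ with probability at most $4p^{-c(r'-r+c)}$. This follows from a union bound over $c$-dimensional subspaces of the left kernel.

(1) Fix a nonzero $x\in O$. By kind (a), $P(\cdot,x,\cdot)$ is a uniform $k\times2k$ matrix on $(A/W)\times(V/O)$. Its rank is below $k$ with probability at most $4p^{-k-1}$, and there are fewer than $p^k$ choices of $x$.

(2) Fix $x\notin O$. The matrix $P(\cdot,x,\cdot)$ vanishes on $W\times O$. So its rank is at least the sum of its ranks on $W\times V$ and on $(A/W)\times O$. The first of these contains a uniform $k\times(k-1)$ matrix by \eqref{e:uniform}. The second is a uniform $k\times k$ matrix by kind (a). Each has rank at least $2k/3$ except with probability $p^{-\Omega(k^2)}$, and there are at most $p^{3k}$ choices of $x$.

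(3) Fix a nonzero $w\in W$. On $V/O$, the form $P(w,\cdot,\cdot)$ has the shape $\left(\begin{smallmatrix}*&S\\S^{\Tr}&0\end{smallmatrix}\right)$, where $S$ is a uniform $k\times k$ matrix by kind (b). Its rank is at least $2\rk S$, which is at least $3k/2$ except with probability $p^{-\Omega(k^2)}$. There are fewer than $p^k$ choices of $w$.

(4) It suffices to exclude $\dim Z=\dim X=6$. There are at most $p^{12k+18k}$ such pairs. By \eqref{e:uniform}, each gives a zero block with probability at most $p^{-36(k-6)}$.

(5) For fixed $y\notin O$, the map $B_y:O\to W^\perp$ is the uniform $k\times k$ matrix from (2), by symmetry of $P$. It is singular with probability at most $4/p$. Now apply Markov's inequality.
\end{proof}

\subsection{Analysis of the Recovery Step}

\begin{proof}[Proof of Proposition~\ref{p:hint}]
Assume that $P$ satisfies Lemma~\ref{l:random}. We first compute a short list of subspaces of dimension at most $15$, one of which contains a nonzero vector of $O$. Put
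\[ M:=\im G,\qquad M_0:=G(W^\perp)\subseteq M\cap O . \]
There are two cases. The algorithm does not know which one holds, so it carries out both constructions.

\emph{Case 1: $M_0=0$.} The image of $G^{\Tr}$ is then a nonzero subspace of $W$. Take a nonzero $w$ in it, and let $K\supseteq O$ be the kernel of $P(w,\cdot,\cdot)$. For a random $y$, property (5) gives $B_yK\supseteq W^\perp$ with probability $1-o(1)$. Then $Z:=(B_yK)^\perp$ is contained in $W$, and $\dim Z\ge k/2\ge6$ by (3).

The space $X:=\{x:P(Z,x,V)=0\}$ contains $O$. Applying (4) to a complement of $O$ in $X$ shows that $O$ has codimension at most $5$ in $X$. So every $6$-dimensional subspace of $X$ contains a nonzero vector of $O$. We add one such subspace to the list.

\emph{Case 2: $M_0\ne0$.} View $M$ as a module for the operators $GB_y$, $y\in V$. By (1), every nonzero $x\in M\cap O$ satisfies
\[ \{GB_yx:y\in V\}=M_0 . \]
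So $M_0$ is a simple submodule, and it lies in every submodule that contains a nonzero vector of $O$.

Let $X$ be a submodule that does not contain $M_0$, so that $X\cap O=0$. Every $B_y$ maps $X$ into $G^{-1}(X)$, which has codimension $\dim M-\dim X$ in $A^*$. Applying (4) to its annihilator gives
\begin{equation}\label{e:dichotomy}
\dim X\le5\qquad\text{or}\qquad\dim M-\dim X\le5 .
\end{equation}

Let $I=M_0\oplus M_1\oplus\dots\oplus M_r$ be the isotypic component of $M_0$ in the socle, where each $M_i$ is isomorphic to $M_0$. If $r=0$, then $I\subseteq O$. If $r\ge1$, then \eqref{e:dichotomy} with $X=M_1$ gives $\dim M_0\le5$, and we claim that $\dim I\le15$. Otherwise some partial sum $X=M_1\oplus\dots\oplus M_i$ has dimension between $6$ and $10$. Its codimension in $M$ is then at least $6$, contrary to \eqref{e:dichotomy}.

In either event, every subspace of $I$ of dimension $\min\{15,\dim I\}$ contains a nonzero vector of $O$. Using Fact~\ref{f:algorithms}(1), we add one such subspace to the list for each isotypic component.

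\emph{Searching the list.} By (1) and (2), a vector $x\in V$ lies in $O$ if and only if all minors of order $k+1$ of $P(\cdot,x,\cdot)$ vanish. On a listed subspace, these minors are polynomials of degree $k+1$ in at most $15$ variables. Their span thus has dimension $\poly(k)$. By the Cauchy--Binet formula and the Schwartz--Zippel lemma, it is spanned with probability $1-o(1)$ by $\poly(k)$ polynomials of the form $\det(S\,P(\cdot,x,\cdot)\,S')$. Here $S$ and $S'$ are random matrices with $k+1$ rows and $k+1$ columns respectively.

We compute these polynomials by interpolation. We then set each coordinate in turn to $1$ and apply Fact~\ref{f:algorithms}(2). On some listed subspace this finds a solution, and every solution is a nonzero $x\in O$. Property (1) now gives $W$. Finally, $O=\{x':P(W,x',V)=0\}$, since any such $x'$ has $\rk P(\cdot,x',\cdot)\le k$.
\end{proof}

\section{Putting it Together}\label{s:together}

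\begin{proof}[Proof of Theorem~\ref{t:main}]
Precede the tree by the map $P\mapsto P\otimes U$, which takes $O(k^3)$ operations. For almost every real $\theta$, the tensor $\Psi(\theta)$ is a nonzero key. By Proposition~\ref{p:sides}, the resulting tree on $\mathcal L$ satisfies the hypotheses of Proposition~\ref{p:path}. So $\Psi$ has an equation $F$ with a circuit of size $\sigma=O(t+k^3)$.

Apply Lemma~\ref{l:prime} to $F$, with $p\ge100\cdot2^\sigma$. Since $\Psi$ has integer coefficients, the identity $F\circ\Psi\equiv0$ is preserved by the homomorphism. The reduced circuit therefore vanishes on every key over $\F_p$, and on at most $1\%$ of $\mathcal L$. As $p$ is odd, the polar tensor of a uniformly random quadratic map is uniform in $\mathcal L$. So the circuit distinguishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:recovery}]
As above, Proposition~\ref{p:path} gives a queried value $a/b$, now with $e=0$. Write the corresponding value of the original tree in lowest terms. Its denominator divides the formal denominator. So substituting $P\otimes U$ gives $a/b=a'/b'$ with $\deg a'\le d$ and $b'\circ\Psi\not\equiv0$.

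Lemma~\ref{l:mult} gives an equation $F$ and a partial derivative $\partial F$ with $H:=(\partial F)\circ\Psi\not\equiv0$. The polynomial $H$ has a constant-free circuit of size $\sigma=\poly(k,t,d)$, and we may assume $\sigma\ge k$. Choose $p$ for $H$ by the constant-free case of Lemma~\ref{l:prime}. For uniform $\theta$ over $\F_p$, with probability $1-o(1)$ both linear maps are invertible and $H(\theta)\ne0$. Thus $\Gamma:=\nabla F(P)$ is nonzero for a $1-o(1)$ fraction of keys.

View $\Gamma$ as a trilinear form on $A^*\times V^*\times V^*$ that is symmetric in the last two arguments. By Fact~\ref{f:subspaces}, $F$ restricts to the zero polynomial on the linear space $\mathcal Y$, which contains $P$. So $\Gamma$ annihilates $\mathcal Y$. In particular,
\[ 0=\langle\Gamma,\ \alpha\otimes(\beta\cdot\xi)\rangle=2\,\Gamma(\alpha,\beta,\xi)\qquad\text{for all }\alpha\in W^\perp,\ \beta\in O^\perp,\ \xi\in V^* . \]
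This says that every slice $G=\Gamma(\cdot,\cdot,\xi)$, viewed as a map $A^*\to V$, sends $W^\perp$ into $O$. We pick a nonzero slice and apply Proposition~\ref{p:hint}.
\end{proof}

\section{The Null Cone over Finite Fields}\label{s:finite}

The previous sections concern large primes. We now consider any fixed field $\F_q$, including the fields $\F_{16}$ and $\F_{256}$ used by Rainbow. The null cone is defined over the algebraic closure, using the Zariski closure of the orbit.

\begin{theorem}\label{t:finite}
Fix a finite field $\F_q$.
\begin{enumerate}
\item Suppose Assumption~\ref{a:rainbow}(2) holds for some ratio with $c_0<c_1+c_2$. Then null cone membership for $3$-tensors over $\F_q$ is not in $\mathsf{BPP}$.
\item Suppose it holds for the ratios $(1,C,1)$ with $C$ arbitrarily large. Then no randomized polynomial-time algorithm approximates the slice rank of $3$-tensors over $\F_q$ within a constant factor.
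\end{enumerate}
\end{theorem}

Part (2) contrasts with characteristic zero. There, slice rank is within a constant factor of the $G$-stable rank \cite{Derksen}, which can be approximated by the scaling algorithms of Do\u{g}an, Sakabe and Walter \cite{DSW}.

The Schwartz--Zippel lemma is of no use over a small field, so we count zero blocks directly. Call $(i,j,l)\in[m]\times[n]\times[n]$ \emph{large} if all three of $i/m$, $j/n$, $l/n$ are at least $1/20$, or if two of them are at least $9/10$.

\begin{lemma}\label{l:blocks}
Let $m\le n\le2m$, and let $P$ be the polar tensor of a uniformly random quadratic map $\F_q^n\to\F_q^m$. With probability $1-q^{-\Omega(n^2)}$, no zero block of $P$ has a large triple of dimensions.
\end{lemma}

\begin{proof}
Fix subspaces of dimensions $i,j,l$. By symmetry, assume $j\le l$. Choose a basis of $V$ that contains bases of the last two subspaces. In every characteristic, the off-diagonal entries of a random polar form, indexed by unordered pairs, are independent and uniform. So the block vanishes with probability at most $q^{-c}$, and there are at most $64q^{e}$ blocks of these dimensions, where
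\[ c:=ij\Big(l-\frac{j+1}2\Big),\qquad e:=i(m-i)+j(n-j)+l(n-l). \]
We check that $c-e\ge n^2/10$ for large triples when $n$ is large.
\begin{itemize}
\item If all three ratios are at least $1/20$, then $c=\Omega(n^3)$ and $e\le n^2$.
\item If $j,l\ge0.9n$, then $c\ge0.4n^2i$ and $e\le ni+0.18n^2$.
\item In the remaining case, $j<n/20$, $i\ge0.9m\ge0.45n$ and $l\ge0.9n$. Then $c\ge0.38n^2j$ and $e\le nj+0.18n^2$.
\end{itemize}
A union bound over at most $n^3$ triples finishes the proof.
\end{proof}

\begin{lemma}\label{l:coupling}
Every $m\times n\times n$ tensor over $\F_q$ in the null cone has a zero block with a large triple of dimensions.
\end{lemma}

\begin{proof}
We use the Hilbert--Mumford criterion over perfect fields \cite{Kempf}. It gives bases over $\F_q$ and integer weights $x_i,y_j,z_l$, each list summing to zero, such that the entry $(i,j,l)$ vanishes whenever $x_i+y_j+z_l\le0$. Sort each list in increasing order.

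Define a random point $(\alpha_1,\alpha_2,\alpha_3)$ as follows. With probability $17/20$, all three coordinates are uniform in $(\frac1{20},\frac9{10}]$. Otherwise, one coordinate chosen at random is uniform in $(0,\frac1{20}]$ and the other two are uniform in $(\frac9{10},1]$. Each coordinate is then uniform in $(0,1]$.

The triple $(i,j,l):=(\lceil\alpha_1m\rceil,\lceil\alpha_2n\rceil,\lceil\alpha_3n\rceil)$ is always large and has uniform marginals. Hence $\mathbb E[x_i+y_j+z_l]=0$, and some large triple has $x_i+y_j+z_l\le0$. Since the weights are sorted, all entries in $[i]\times[j]\times[l]$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
In both parts $v<m$, so $m\le n\le2m$. For (1), every key is in the null cone by Lemma~\ref{l:gap} and \eqref{e:gamma}. A random quadratic map is outside it with probability $1-o(1)$, by Lemmas~\ref{l:blocks} and~\ref{l:coupling}. So a membership test, amplified by repetition, distinguishes.

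For (2), the block $W\times O_1\times O_1$ shows that a key has slice rank at most $o_2+2v=3k$. By Lemma~\ref{l:blocks}, a random quadratic map has slice rank greater than $m/10=(C+1)k/10$ with probability $1-o(1)$. The gap $(C+1)/30$ exceeds any given constant when $C$ is large.
\end{proof}

\section{Applications to Invariant Theory}\label{s:invariants}

So far our tensors have been symmetric in two arguments, and an invariant of general tensors could vanish on all of them. We remove the symmetry by passing to an off-diagonal block.

\begin{theorem}\label{t:invariants}
Suppose Assumption~\ref{a:rainbow}(1) holds with ratio $(1,5,1)$. Then every nonzero polynomial on $\C^N\otimes\C^N\otimes\C^N$ that vanishes on the null cone needs arithmetic circuits of size $N^{\omega(1)}$. The same holds for every nonconstant invariant of $\SL_N\times\SL_N\times\SL_N$.
\end{theorem}

\begin{proof}
For $N>21$, put $k:=\lceil2N/7\rceil$. Then $3k<N$, $2N\le n=7k$ and $N\le m=6k$. Let $\pi(P)$ be the subtensor of $P\in\mathcal L$ on the indices $[N]\times[N]\times\{N+1,\dots,2N\}$. The last two index sets are disjoint, so $\pi$ is surjective.

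If $P$ is a key, then $\pi(P)$ has slice rank at most $3k<N$. We recall from \cite{BCC} why it is then in the null cone. Take a zero block with codimensions $r_1+r_2+r_3<N$, and extend bases of its three subspaces. In the $a$th factor, give weight $-r_a/N$ to the basis vectors inside the subspace and $1-r_a/N$ to the others. These weights sum to zero, and every nonzero entry has total weight at least $1-(r_1+r_2+r_3)/N>0$.

So if a nonzero polynomial $F$ vanishes on the null cone, then $F\circ\pi$ is an equation for $\Psi$ with no larger circuit size. By Lemma~\ref{l:prime}, it gives a distinguisher over a large prime field. The assumption then bounds its size from below. If $J$ is a nonconstant invariant, we apply this to $J-J(0)$, which vanishes on the null cone by continuity.
\end{proof}

A succinct encoding in the sense of \cite{GIMOWW} is a small circuit with auxiliary inputs whose specializations are the listed invariants. If these invariants define the null cone, or separate orbit closures, then at least one of them is nonconstant. Theorem~\ref{t:invariants} therefore rules out both kinds of encoding for this action.

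\begin{remark}
Easy equations do exist at very small slice rank. Let $s:=\lfloor\sqrt N\rfloor$, and flatten an $s\times s\times s^2$ subtensor into an $s^2\times s^2$ matrix. If the slice rank is $r$, this matrix has rank at most $rs$, so its determinant vanishes when $r<s$. The proof above shows that an easy equation for slice rank $0.9N$ would already give a distinguisher for Rainbow. We do not know where between $\sqrt N$ and linear slice rank the equations become hard.
\end{remark}

\end{document}
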